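\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{quest}{Question}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\title{Goldie fields of primitive quotients with integral central character}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Joseph conjectured that the Goldie field of every primitive quotient of the enveloping algebra of a complex semisimple Lie algebra is a Weyl skew field. Premet found counterexamples with non-integral central character, but his obstruction vanishes for integral central characters in the classical types. We show that the conjecture fails for integral central characters too, in types $B$, $C$ and $D$ of all sufficiently large ranks, and that it fails for the trivial central character of $\fsp_{16}$. The proof reduces the Goldie field modulo primes and shows that certain nilpotent orbits are not birationally symplectomorphic to any cotangent bundle.
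\end{abstract}
\maketitle

\section{Introduction}
Darboux's theorem says that a symplectic manifold has no local invariant other than its dimension. For an algebraic symplectic variety one can ask for more, namely for Darboux coordinates that generate the function field. Questions of this kind for duals of Lie algebras go back to Vergne \cite{Vg}. Many nilpotent orbits in a semisimple Lie algebra have such coordinates, because they are open in the cotangent bundle of a partial flag variety. In type $A$ this is true of every nilpotent orbit, and explicit coordinates are given by Babich \cite{Ba}.

The noncommutative form of the question concerns primitive ideals. Let $\g$ be a complex semisimple Lie algebra and let $I$ be a primitive ideal of $U(\g)$. The associated variety of $I$ is the closure of a nilpotent orbit $\cO$, and one regards $U(\g)/I$ as a quantization of $\cO$. The length of $\gr(U(\g)/I)$ at the generic point of $\cO$ is the \emph{multiplicity} of $I$. By Goldie's theorem, $U(\g)/I$ has a ring of fractions $M_r(D)$ with $D$ a division ring. We call $r$ the \emph{Goldie rank} and $D$ the \emph{Goldie field} of $I$. The role of Darboux coordinates is played by the generators of a Weyl algebra $A_m(\CC)$, whose quotient division ring $D_m(\CC)$ is called a \emph{Weyl skew field}. Motivated by the conjecture of Gelfand and Kirillov \cite{GK}, Joseph conjectured in 1976 that every Goldie field is a Weyl skew field (see \cite[\S1.3]{Pr2}). This holds for minimal primitive ideals by work of Conze \cite{Co}, and for all primitive ideals in type $A$ by work of Joseph \cite[Theorem 10.3]{Jo}.

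In full generality the conjecture was disproved by Premet. The ideal $I$ determines an irreducible finite-dimensional module $V$ over the finite $W$-algebra of $\cO$, up to the action of a finite group. The multiplicity of $I$ is $(\dim V)^2$ times the size of the orbit of $V$ \cite{Lo1}. Premet \cite[Theorems A and B]{Pr2} proved that the Goldie rank divides $\dim V$, with equality if the Goldie field is the Weyl skew field of the expected dimension. He then observed that equality fails for the maximal ideal of $U(\fsp_{2n})$, $n\ge3$, with central character $\rho/2$. Losev and Panin \cite{LP} explained this example through the index of an Azumaya algebra.

This obstruction says nothing about ideals of multiplicity one. It also says nothing about ideals with integral central character, since for these the Goldie rank equals $\dim V$, except possibly for one orbit in type $E_8$ \cite{Lo2,Lo3}. To our knowledge Joseph's conjecture has remained open in both cases. Our main result shows that it fails even when both conditions hold. In particular, the converse of Premet's Theorem B is false.

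\begin{thm}\label{thm:main}
\begin{enumerate}
\item Let $\g$ be $\fsp_{2n}$ with $n\ge6$, or $\fso_N$ with $N$ even and $N\ge24$, or $\fso_N$ with $N$ odd and $N\ge37$. Then $U(\g)$ has a completely prime primitive ideal, of multiplicity one and with integral central character, whose Goldie field is not a Weyl skew field.
\item Let $\g=\fsp_{2n}$ with $n=5$ or $n\ge7$, and let $\cO$ have Jordan type $(3^2,2^{n-4},1^2)$. Then no primitive ideal with associated variety $\overline{\cO}$ has a Weyl skew field as its Goldie field. If $n$ is even, some of these ideals have trivial central character.
\end{enumerate}
\end{thm}

We deduce this from a negative answer to the commutative question.

\begin{thm}\label{thm:poisson}
Let $k$ be an algebraically closed field of characteristic zero. Let $\cO'\subseteq\fso_n$ be a nilpotent orbit whose Jordan type $\lambda$ has $\ell\ge1$ odd parts, put $i=(n-\ell)/2$, and suppose that
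\begin{equation}\label{eq:ineq}
\dim\cO'<i(2n-3i-1).
\end{equation}
Let $\cO\subseteq\fsp_{2n}$ be the orbit whose Young diagram is obtained from $\lambda$ by adding a first column of length $n$. Then for every $e\ge0$, the variety $\cO\times\Aff^{2e}$ is not birationally symplectomorphic to the cotangent bundle of any variety.
\end{thm}

Our strategy is the one that Bell, Ingalls and Ramkumar \cite{BIR} used to compare quotient division rings of rings of differential operators on curves. A quotient division ring cannot itself be reduced modulo a prime. However, any finite amount of information about it lives in a smaller localization which can be reduced. After reduction the ring is finite over its centre, and the birational geometry of the centre supplies an obstruction. Related reductions appear in \cite{Pr1,Pr2,Ti}.

The difficulty in our setting is that for an ideal of multiplicity one the reduction has the same degree as that of a Weyl skew field, and its centre is just the function field of $\cO$. We therefore keep track of the Poisson bracket on the centre, in the manner of Belov-Kanel and Kontsevich \cite{BK}. A determinant estimate bounds the degrees of the resulting birational maps independently of the prime. This lets us return to characteristic zero, as Tsuchimoto \cite{Ts} and the authors of \cite{BK} do for polynomial maps.

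We then show that if a symplectic variety is birational to a cotangent bundle, its reductions by vector groups are, after adjoining indeterminates, rational over a base of at most half their dimension. This step is a Poisson analogue of the ruled residue theorem \cite{Oh}. For other uses of valuations on Poisson fields see \cite{GZ} and its references. Finally, one of the reductions of $\cO$ is a twisted form of $\cO'$, and a theorem of Karpenko \cite{Ka} on quadratic forms shows that it has no such structure.

We prove Theorem \ref{thm:poisson} in \S2 and Theorem \ref{thm:main} in \S3. In \S4 we comment on the hypotheses and on the cases that remain open.

\section{Proof of Theorem \ref{thm:poisson}}
We write $Z(F)$ for the Poisson centre of a Poisson field $F$, and we call a subfield \emph{Poisson commutative} if the bracket vanishes on it. In characteristic zero a derivation extends uniquely to an algebraic extension, and it commutes with the trace of a finite extension. We use both facts freely. Our first lemma gives a criterion for rationality over a Poisson commutative subfield.

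\begin{lem}\label{lem:tower}
Let $K_0\subseteq K_1\subseteq\cdots\subseteq K_d=\Phi$ be Poisson fields of characteristic zero, with $K_0$ Poisson commutative. Suppose that each $K_j$ has transcendence degree at most one over $K_{j-1}$, and is generated over $K_{j-1}$ by subsets $B_1,B_2,\ldots$ (depending on $j$) such that
$$\{K_{j-1},B_t\}\subseteq K_{j-1}(B_1\cup\cdots\cup B_{t-1})\qquad\text{for all }t\ge1.$$
Then $\Phi$ is purely transcendental over a Poisson commutative subfield containing $Z(\Phi)$.
\end{lem}
\begin{proof}
By descending induction we construct Poisson subfields $M_j\supseteq Z(\Phi)$ such that $M_j=Z(M_j)K_j$ and $\Phi$ is purely transcendental over $M_j$. The field $M_0$ is then Poisson commutative, as required. We start with $M_d=\Phi$.

Given $M_j$, let $E=Z(M_j)K_{j-1}$. This is a Poisson subfield over which $M_j$ has transcendence degree at most one. Moreover $M_j$ is generated over $E$ by the $B_t$, and $\{E,B_t\}\subseteq E(B_1\cup\cdots\cup B_{t-1})$.

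Let $E'$ be the Poisson centralizer of $E$ in $M_j$. Suppose that some $c\in E'$ is transcendental over $E$. Then $\{c,-\}$ vanishes on $E(c)$, and hence on its algebraic extension $M_j$. So $c\in Z(M_j)\subseteq E$, which is absurd. Thus $M_{j-1}:=EE'$ is algebraic over $E$, and therefore $E'$ commutes with all of $M_{j-1}$. It follows that $M_{j-1}$ is a Poisson subfield containing $Z(\Phi)$, and that $M_{j-1}=Z(M_{j-1})K_{j-1}$.

We next make an observation. Let $P$ be a field between $M_{j-1}$ and $M_j$ with $\{E,P\}\subseteq P$, and let $b\in M_j$ be algebraic over $P$ with $\{E,b\}\subseteq P$. Then $b\in P$. Indeed, for $x\in E$ the derivation $\{x,-\}$ preserves $P$ and $P(b)$, and so it kills $b-\Tr_{P(b)/P}(b)/[P(b):P]$. This element therefore lies in $E'\subseteq P$.

If $M_j\ne M_{j-1}$, take the least $t$ for which there is some $u\in B_t\setminus M_{j-1}$. Then $\{E,u\}\subseteq M_{j-1}$, so the observation shows that $u$ is transcendental over $M_{j-1}$. The field $P=M_{j-1}(u)$ satisfies $\{E,P\}\subseteq P$, and $M_j$ is algebraic over it. Applying the observation to $B_1,B_2,\ldots$ in turn gives $M_j=M_{j-1}(u)$. This completes the induction.
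\end{proof}

We obtain towers of this kind by taking leading terms in the function field of a cotangent bundle.

\begin{lem}\label{lem:lead}
Let $Y$ be a smooth irreducible $k$-variety and let $F=k(T^*Y)$. Suppose that $F=F_*(a_1,\ldots,a_s)$ is purely transcendental over a subfield $F_*\supseteq k$, and that the $F_*$-automorphisms $a\mapsto a+c$, $c\in k^s$, preserve the bracket. Let $\tau_1,\ldots,\tau_s$ be Poisson central indeterminates. Then $\Phi=F_*(\tau_1,\ldots,\tau_s)$ is purely transcendental over a Poisson commutative subfield containing $Z(\Phi)$.
\end{lem}
\begin{proof}
The field $F_*$ is the fixed field of a group of Poisson automorphisms, so it is a Poisson subfield. By hypothesis, $f(a)\mapsto f(a+\tau/\varepsilon)$ is a Poisson embedding of $F$ into $F(\tau)((\varepsilon))$, where $\varepsilon$ is central. For $f\ne0$ we write
$$f(a+\tau/\varepsilon)=\varepsilon^{-\deg f}\big(f^\circ+O(\varepsilon)\big),\qquad f^\circ\neq0.$$
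If $f$ is a polynomial in $a$ over $F_*$, then $f^\circ$ is its top homogeneous part evaluated at $\tau$. The map $f\mapsto f^\circ$ is multiplicative, so its image lies in $\Phi$ and generates $\Phi$. Comparing leading coefficients shows that
\begin{equation}\label{eq:lead}
\{f^\circ,g^\circ\}\ \text{ is either zero or equal to }\ \{f,g\}^\circ.
\end{equation}

Choose a transcendence basis $y_1,\ldots,y_d$ of $k(Y)$, and let $\eta_j\in F$ be the symbol of $\partial/\partial y_j$. The fields $F_j=k(Y)(\eta_1,\ldots,\eta_j)$ are Poisson subfields with $\{\eta_j,F_{j-1}\}\subseteq F_{j-1}$. Let $K_j$ be the field generated by the $f^\circ$ with $0\ne f\in F_j$. By \eqref{eq:lead}, each $K_j$ is a Poisson subfield of $K_d=\Phi$, and $K_0$ is Poisson commutative.

Any two nonzero $f,g\in F_j$ satisfy a nontrivial polynomial relation over $F_{j-1}$. Its terms of highest degree give a nontrivial relation between $f^\circ$ and $g^\circ$ over $K_{j-1}$. Hence $K_j$ has transcendence degree at most one over $K_{j-1}$.

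Let $B_t$ be the set of $f^\circ$ with $f\in F_{j-1}[\eta_j]$ monic of degree $t$ in $\eta_j$. These sets generate $K_j$ over $K_{j-1}$. For such an $f$ and for $g\in F_{j-1}$, the polynomial $\{g,f\}$ has degree less than $t$ in $\eta_j$, because $f$ is monic. So \eqref{eq:lead} gives $\{g^\circ,f^\circ\}\in K_{j-1}(B_1\cup\cdots\cup B_{t-1})$. The Leibniz rule extends this from the $g^\circ$ to all of $K_{j-1}$, and Lemma \ref{lem:tower} applies.
\end{proof}

To use this we need coordinates on the orbit $\cO$ of Theorem \ref{thm:poisson}. We write elements of $\fsp_{2n}$ as
$$X=\begin{pmatrix}A&B\\ C&-A^{\mathsf t}\end{pmatrix},\qquad B=B^{\mathsf t},\quad C=C^{\mathsf t}.$$
Let $H\subseteq{\rm Sp}_{2n}$ be the subgroup of block upper triangular matrices. Its unipotent radical $H_u$ is the additive group of symmetric matrices. We put
$$\cO^\circ=\{X\in\cO:\det C\ne0\},\qquad \widetilde{\cO}=\{(X,w): X\in\cO^\circ,\ w^2=\det C\}.$$
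The group $H$ acts on $\widetilde\cO$: an element with upper left block $g$ sends $C$ to $(g^{-1})^{\mathsf t}Cg^{-1}$ and $w$ to $w/\det g$. The next lemma holds over any algebraically closed field of characteristic different from two.

\begin{lem}\label{lem:model}
For $X\in\cO^\circ$, let $a$ be the symmetric part of $AC^{-1}$ and let $T=A-aC$. Then $X\mapsto(a,C,T)$ is an isomorphism from $\cO^\circ$ onto the variety of triples in which $a$ is symmetric, $C$ is symmetric and invertible, and $T\in\fso(C)$ is nilpotent of Jordan type $\lambda$. The group $H_u$ fixes $C$ and $T$ and acts on $a$ by translations. In particular, $\dim\cO=n(n+1)+\dim\cO'$.
\end{lem}
\begin{proof}
An element $S\in H_u$ fixes $C$ and replaces $A$ by $A+SC$. So it is enough to describe the elements of $\cO^\circ$ with $a=0$. For these, $CT$ is skew-symmetric, which means that $T\in\fso(C)$. Conjugation by ${\rm diag}(1,C^{-1})$ takes $X$ to
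$$\begin{pmatrix}T&BC\\ 1&T\end{pmatrix},$$
so the $k[t]$-module defined by $X$ is the cokernel of $(t-T)^2-BC$. Elements of $\cO$ have exactly $n$ Jordan blocks, and $\dim\ker X=n$ holds if and only if $B=T^2C^{-1}$. This matrix is symmetric, and for this value of $B$ the module is the cokernel of $t(t-2T)$. Its $n$ invariant factors are those of $t-2T$ multiplied by $t$. Hence $X\in\cO$ if and only if $T$ has Jordan type $\lambda$.
\end{proof}

The obstruction comes from the quadratic form with generic matrix $C$. We use the following theorem of Karpenko \cite{Ka}. Let $q$ be a nondegenerate quadratic form over a field $L$, and let $\cG$ be its variety of totally isotropic subspaces of dimension $i$. \emph{If every closed point of $\cG$ has degree divisible by $2^i$, and $q$ has Witt index exactly $i$ over $L(\cG)$, then $\cG$ is $2$-incompressible. In particular, every rational map $\cG\dashrightarrow\cG$ is dominant.} We also use the Lang--Nishimura lemma: a rational map from a smooth variety with a point over some field to a projective variety produces a point of the target over that field.

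\begin{lem}\label{lem:incomp}
Let $n=2i+\ell$ with $i,\ell\ge1$, and let $q$ be the form given by a generic symmetric $n\times n$ matrix $C$. Let $L$ be a purely transcendental extension of $k(C)$ or, if $\ell\ne2$, of $k(C)(\sqrt{\det C})$. Then every rational map from $\cG$ to itself over $L$ is dominant.
\end{lem}
\begin{proof}
We check Karpenko's two conditions. Let $L'=L(\sqrt{\det C})$. By Gram--Schmidt, $L'$ is purely transcendental over a rational function field $k(t_1,\ldots,t_{n-1})$, and
$$q_{L'}\cong\langle t_1,\ldots,t_{n-1},\,t_1\cdots t_{n-1}\rangle.$$
Put $h=\lfloor(n-1)/2\rfloor$. Let $\mathcal D$ be the even Clifford algebra of $q_{L'}$ if $n$ is odd, and one of its two simple factors if $n$ is even. This is a central simple algebra of degree $2^h$; see \cite[Chapter V]{Lam}. It is generated by $2h$ anticommuting elements. Up to sign, their squares are $t_j(t_1\cdots t_{n-1})$ for $j\le n-1$ if $n$ is odd, and $t_jt_{n-1}$ for $j\le n-2$ if $n$ is even. In both cases these monomials are independent modulo squares. So the $2^{2h}$ ordered products of distinct generators have distinct degrees modulo $\ZZ^{n-1}$, and taking leading terms shows that $\mathcal D$ is a division algebra.

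The Brauer class of $\mathcal D$ does not change when hyperbolic planes are removed from $q$. Hence, if $q$ has Witt index at least $j$ over an extension $E$ of $L'$, where $2j<n$, then $\mathcal D_E$ has index at most $2^{h-j}$. If $E/L'$ is finite, it follows that $2^j$ divides $[E:L']$. Taking $j=i$ gives the first condition over $L'$, and hence also over $L$.

For the second condition, suppose first that $\ell\ne2$. A tower of at most $i$ quadratic extensions gives a field $E\supseteq L'$ with $\cG(E)\neq\emptyset$. The Witt index of $q_E$ is exactly $i$. This is clear if $\ell=1$, and if $\ell\ge3$ it holds because $2^{i+1}$ does not divide $[E:L']$. By the Lang--Nishimura lemma, the Witt index over $L(\cG)$ is then also $i$. If $\ell=2$, a larger Witt index would make $q$ hyperbolic over $L(\cG)$. This is impossible, since $\det C$ is not a square in $L$ and $\cG$ is geometrically integral.
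\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
For later use we prove slightly more: \emph{if $\ell\ne2$, the conclusion also holds with $\widetilde\cO$ in place of $\cO$.}

Let $F$ be the function field of $\cO\times\Aff^{2e}$, or of $\widetilde\cO\times\Aff^{2e}$ in the additional case, and suppose that $F\cong k(T^*Y)$ as Poisson fields. The group $H_u$ and the translations of $\Aff^{2e}$ act on $F$ by Poisson automorphisms. By Lemma \ref{lem:model}, the hypotheses of Lemma \ref{lem:lead} hold, with $F_*$ the field of invariants of these two groups. We conclude that $\Phi=F_*(\tau)$ is purely transcendental over a Poisson commutative subfield $E\supseteq Z(\Phi)$.

Let $L=k(C)(\tau)$, with $\sqrt{\det C}$ adjoined in the additional case. The entries of $C$ are the Hamiltonians of the action of $H_u$, so $L\subseteq Z(\Phi)\subseteq E$. By Lemma \ref{lem:model}, $\Phi$ is the function field of the $L$-variety $\cO'_q$ of nilpotent elements of type $\lambda$ in $\fso(q)$. This variety is smooth, and it is geometrically integral because $\lambda$ has an odd part.

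Now $E$ is a Poisson commutative subfield of the function field of a symplectic $k(\tau)$-variety of dimension $n(n+1)+\dim\cO'$. Its transcendence degree over $k(\tau)$ is therefore at most half of this number. Together with \eqref{eq:ineq}, this gives
\begin{equation}\label{eq:small}
{\rm trdeg}_L\,E\le\tfrac12\dim\cO'<\tfrac12\,i(2n-3i-1)=\dim\cG.
\end{equation}

We claim that $\cO'_q$ and $\cG$ have points over the same extensions of $L$. Given a nilpotent element of type $\lambda$, complete it to an $\mathfrak{sl}_2$-triple. The positive weight spaces of the triple span a totally isotropic subspace of dimension $\sum_j\lfloor\lambda_j/2\rfloor=i$. Conversely, suppose that $q$ is the sum of $i$ hyperbolic planes and $\langle c_1,\ldots,c_\ell\rangle$. Each pair of even parts $2s,2s$ of $\lambda$ can be realized on $2s$ hyperbolic planes, and each odd part $2s+1$ on the sum of $s$ hyperbolic planes and one $\langle c_j\rangle$. This proves the claim.

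In particular $\cG$ has a point over $\Phi$. Since $\Phi$ is purely transcendental over the infinite field $E$, it also has a point over $E$. Let $\cG_0\subseteq\cG$ be the closure of the image of this point. By \eqref{eq:small}, $\cG_0\ne\cG$. The inclusion $E\subseteq\Phi$ gives a rational map $\cO'_q\dashrightarrow\cG_0$. By the claim, $\cO'_q$ has a point over $L(\cG)$, so the Lang--Nishimura lemma gives a point of $\cG_0$ over $L(\cG)$. This is a rational map $\cG\dashrightarrow\cG$ that is not dominant, contradicting Lemma \ref{lem:incomp}.
\end{proof}

The factor $\Aff^{2e}$ allows us to move these examples into other classical Lie algebras.

\begin{lem}\label{lem:lift}
Let $\cO\subseteq\fsp_{2n}$ be as in Theorem \ref{thm:poisson}. Each of the following orbits is birationally symplectomorphic to $\cO\times\Aff^{2e}$ for some $e$:
\begin{enumerate}
\item for $n'\ge n$, the orbit in $\fsp_{2n'}$ obtained from $\cO$ by adding $2(n'-n)$ parts equal to $1$;
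\item for $N\ge4n$, the orbit in $\fso_N$ obtained from $\cO$ by adding a first column of length $N-2n$.
\end{enumerate}
\end{lem}
\begin{proof}
We use the construction of Kraft and Procesi \cite{KP}. Let $V$ and $W$ be spaces with nondegenerate forms, one symmetric and the other alternating, with $\dim W\ge2\dim V$. Let $\Gamma$ be the isometry group of $V$, and let $\cO_0$ be a nilpotent orbit of $\Gamma$. The space $\Hom(V,W)$ is symplectic, with moment maps $f\mapsto f^*f$ and $f\mapsto ff^*$. The second of these identifies the Hamiltonian reduction
$$\{f\text{ injective}: f^*f\in\cO_0\}/\Gamma$$
with the orbit obtained from $\cO_0$ by adding a first column of length $\dim W-\dim V$.

Write $W=W_1\oplus W_1^*\oplus W_0$ with $W_1$ isotropic and $\dim W_1=\dim V$. Then $\Hom(V,W)=T^*\Hom(V,W_1)\times\Hom(V,W_0)$. Up to birational equivalence we may replace $\Hom(V,W_1)$ by the open set $\mathcal E$ of isomorphisms, on which $\Gamma$ acts freely.

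For (1), take $V$ orthogonal of dimension $n$ and $\cO_0=\cO'$, and write $W_0=W_2\oplus W_2^*$ with $W_2$ isotropic. The map $(f_1,f_2)\mapsto(f_1,f_2f_1^{-1})$ identifies $\mathcal E\times\Hom(V,W_2)$ with $\mathcal E\times\Hom(W_1,W_2)$, where $\Gamma$ acts trivially on the second factor. So the reduction is birationally the product of $T^*\Hom(W_1,W_2)$ with the reduction for $W_0=0$, which is $\cO$.

For (2), take $V$ symplectic of dimension $2n$ and $\cO_0=\cO$. The quotient $\mathcal E/\Gamma$ is the variety of nondegenerate alternating forms on $W_1$, which is open in an affine space. All such forms over a field are equivalent, so the bundle $\mathcal E\to\mathcal E/\Gamma$ is generically trivial. The reduction is therefore birationally $T^*(\mathcal E/\Gamma)\times\Hom(V,W_0)\times\cO$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
We first record how a finite set of identities in a ring of fractions can be specialized. Compare the proof of the main theorem of \cite{BIR} and \cite[\S2]{Pr1}. If $\Lambda$ is a $\CC$-algebra with a fixed finite generating set and $R\subseteq\CC$ is a subring, we write $\Lambda_R$ for the $R$-algebra generated by that set.

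\begin{lem}\label{lem:spread}
Let $\Lambda$ be a finitely generated prime noetherian $\CC$-algebra. Let $x_1,\ldots,x_t$ be elements of its ring of fractions that satisfy a given finite set of noncommutative polynomial relations. Then there are regular elements $b,c\in\Lambda$ with the following property, for every sufficiently large finitely generated ring $R\subseteq\CC$. The elements $b$, $c$ and $bx_j$ lie in $\Lambda_R$, and whenever $\theta$ is a ring homomorphism on $\Lambda_R$ with $\theta(b)$ and $\theta(c)$ invertible, the elements $\bar x_j=\theta(b)^{-1}\theta(bx_j)$ satisfy the same relations, with $\theta$ applied to the coefficients.
\end{lem}
\begin{proof}
Choose a regular $b$ with all $bx_j\in\Lambda$. Choose a regular $c$ with $\omega c\in\Lambda$ for every word $\omega$ in the $x_j$ whose length is at most the degree of the relations. Let $R$ contain the coefficients of the relations and be large enough that all these elements lie in $\Lambda_R$. The identities $b\,(x_j\omega c)=(bx_j)(\omega c)$ give $\theta(\omega c)=\omega(\bar x)\theta(c)$, by induction on the length of $\omega$. Now multiply a relation on the right by $c$, apply $\theta$, and cancel $\theta(c)$.
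\end{proof}

We use two standard facts about a simple Lie algebra $\g$ in large characteristic $p$. Put $\FF=\overline{\FF}_p$, fix a Chevalley basis $\{y_\alpha\}$, and let $G$ be the simply connected group over $\FF$. The $\FF$-algebra map
$$\zeta:S(\g_\FF)\to U(\g_\FF),\qquad y_\alpha\mapsto y_\alpha^p-y_\alpha^{[p]},$$
identifies $S(\g_\FF)$ with the $p$-centre. It is equivariant if $G$ acts on $S(\g_\FF)$ through Frobenius, and $U(\g_\FF)$ is a finite module over its image.

The first fact follows from Veldkamp's description of the centre (see \cite{Ve} and \cite[\S3]{Pr1}). If a Harish-Chandra character is given by a weight with coordinates in $\FF_p$, then the corresponding quotient of $U(\g_\FF)$ is supported over the nilpotent cone.

For the second, recall that if a ring is flat over $\ZZ/p^2$, then the centre of its reduction modulo $p$ has a Poisson bracket, computed from lifts as $\{z,z'\}=-[\tilde z,\tilde z']/p$. For a Weyl algebra this is the standard bracket, with $\{\partial_j^p,x_j^p\}=1$ \cite{BK}. For $U(\g_{\ZZ/p^2})$, Kac and Radul \cite{KR} showed that $\{\zeta(y),\zeta(y')\}=\zeta([y,y'])$ for $y,y'\in\g_{\FF_p}$.

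By the degree of a rational function we mean the larger of the degrees of its numerator and denominator in lowest terms.

\begin{prop}\label{prop:modp}
Let $\g$ be a classical simple Lie algebra. Let $I$ be a primitive ideal of $U(\g)$ of multiplicity $\mu$, with associated variety $\overline\cO$ of dimension $2d$, and suppose that its Goldie field is a Weyl skew field. Then there are a constant $\kappa$ and infinitely many primes $p$ for which there is an embedding of $\FF(\cO)$ into $\FF(z_1,\ldots,z_{2d})$ such that:
\begin{enumerate}
\item the extension has degree at most $\mu$;
\item $\FF(z)$ is the function field of an irreducible $G$-variety with a finite equivariant map to $\overline\cO_\FF$ that induces the embedding;
\item the coordinate functions $y_\alpha$ are sent to rational functions of degree at most $\kappa$;
\item the embedding is Poisson for the standard bracket on $\FF(z)$.
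\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal A=U(\g)/I$, and identify its ring of fractions with $M_r(D_m(\CC))$. Write $y_\alpha=\beta^{-1}\gamma_\alpha$, where $0\ne\beta\in A_m(\CC)$ and $\gamma_\alpha\in M_r(A_m(\CC))$. Let $\kappa_0$ bound the total degrees of $\beta$ and of the entries of the $\gamma_\alpha$.

\emph{The ring of coefficients.} We apply Lemma \ref{lem:spread} twice. First take $\Lambda=\mathcal A$. The elements are the Weyl generators, the matrix units, the $y_\alpha$ and $\beta^{-1}$. The relations are those defining $M_r(A_m)$, together with $\beta y_\alpha=\gamma_\alpha$ and $\beta\beta^{-1}=\beta^{-1}\beta=1$. This gives regular elements $b,c\in\mathcal A$. Next take $\Lambda=M_r(A_m(\CC))$. The elements are the Weyl generators, the matrix units and the $y_\alpha$, and the relations are $\beta y_\alpha=\gamma_\alpha$ and the bracket relations of $\g$. This gives regular elements $b',c'\in M_r(A_m(\CC))$, each of which divides a nonzero element of $A_m(\CC)$.

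Choose $R$ large enough for both applications and for these two divisibilities. Let it contain the coefficients of a generating set of $I$ and the coordinates of a weight giving the central character of $I$. We invert a nonzero coefficient of $\beta$ and of each of the two multiples of $b'$ and $c'$. The modules $\mathcal A/b\mathcal A$ and $\mathcal A/c\mathcal A$ have Gelfand--Kirillov dimension less than $2d$, since $b$ and $c$ are regular. Enlarging $R$ and applying generic freeness to associated graded modules, we may assume that for every homomorphism $R\to\FF$ the following hold, where $\mathcal A_\FF=\mathcal A_R\otimes_R\FF$:
\begin{itemize}
\item $\mathcal A_\FF$ has the same Hilbert function as $\mathcal A$, and $\gr\mathcal A_\FF$ has support $\overline\cO_\FF$;
\item $\overline\cO_\FF$ is irreducible, with the same dimension and degree as $\overline\cO$;
\item $\mathcal A_\FF/b\mathcal A_\FF$ and $\mathcal A_\FF/c\mathcal A_\FF$ have Gelfand--Kirillov dimension less than $2d$.
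\end{itemize}
The ring $R$ maps to a number field, and infinitely many primes split completely in that field. So there are homomorphisms $R\to\ZZ_p$ for infinitely many $p$. We fix one, with $p$ large and $p>\mu$.

\emph{The centre modulo $p$.} Let $P$ be a minimal prime of $\mathcal A_\FF$ such that $\mathcal B=\mathcal A_\FF/P$ has Gelfand--Kirillov dimension $2d$. The ideal $I\cap U(\g_R)$ is stable under the divided powers of the operators ${\rm ad}\,y_\alpha$ for root vectors $y_\alpha$, so $G$ acts on $\mathcal A_\FF$. Being connected, $G$ fixes $P$.

The support of $\mathcal B$ over the $p$-centre is thus an irreducible $G$-stable variety of dimension $2d$. By the first fact above it is the closure of a nilpotent orbit, and so it is a cone. For homogeneous $f$, the symbol of $\zeta(f)$ is $f^p$, up to applying Frobenius to the coefficients. Up to the same twist, this cone therefore contains the support of $\gr\mathcal B$. The latter has dimension $2d$ and lies in $\overline\cO_\FF$. Hence both are equal to $\overline\cO_\FF$.

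So $\mathcal B$ is finite over $\FF[\overline\cO]$, and its ring of fractions is $Q=\mathcal B\otimes_{\FF[\overline\cO]}\FF(\cO)$. The algebra $\mathcal B$ contains a free $\FF[\overline\cO]$-module of rank $\dim_{\FF(\cO)}Q$, and the generators $\zeta(y_\alpha)$ have filtration degree $p$. Comparing Hilbert functions gives
\begin{equation}\label{eq:rank}
\dim_{\FF(\cO)}Q\le\mu p^{2d}.
\end{equation}

The elements $b$ and $c$ are invertible in $Q$, since otherwise $\mathcal B/b\mathcal B$ or $\mathcal B/c\mathcal B$ would have dimension $2d$. Lemma \ref{lem:spread} therefore gives a homomorphism $\iota:M_r(A_m(\FF))\to Q$ with $y_\alpha=\iota(\beta)^{-1}\iota(\gamma_\alpha)$. The ring $M_r(A_m(\FF))$ is Azumaya of degree $rp^m$ over its centre $\FF[z_1,\ldots,z_{2m}]$, where the $z_j$ are the $p$-th powers of the Weyl generators. The $\iota(z_j)$ commute with the $y_\alpha$, so they generate a central subfield $Z_1$ of $Q$.

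The subring generated by $Z_1$ and the image of $\iota$ is central simple of degree $rp^m$ over $Z_1$. It contains the inverse of each of its elements that is invertible in $Q$. Hence it contains the $y_\alpha$ and is equal to $Q$. So $Z_1$ is the centre of $Q$, which has transcendence degree $2d$, and thus $d\le m$. By \eqref{eq:rank},
$$[Z_1:\FF(\cO)]\,r^2p^{2m}\le\mu p^{2d}.$$
Since $p>\mu$, we get $m=d$. It follows that $Z_1=\FF(z_1,\ldots,z_{2d})$, that $Q=M_r(D_d(\FF))$, and that (1) holds. The spectrum of the centre of $\mathcal B$ gives (2).

\emph{The bracket.} If an element of $A_d(\ZZ/p^2)$ is central modulo $p$, then its $p$-th power is central. Inverting those of these powers that are nonzero modulo $p$ gives a flat $\ZZ/p^2$-algebra $\mathcal W$ with $\mathcal W/p\mathcal W=D_d(\FF_p)$. The elements $\beta,b',c'$ are invertible in $M_r(\mathcal W)$, because they are invertible modulo $p$. By the second application of Lemma \ref{lem:spread}, the assignment $y_\alpha\mapsto\beta^{-1}\gamma_\alpha$ defines a homomorphism $U(\g_{\ZZ/p^2})\to M_r(\mathcal W)$. We may therefore compute $\{\zeta(y),\zeta(y')\}$ in $\FF_p(z)$ using lifts that come from $U(\g_{\ZZ/p^2})$. The formula of Kac and Radul now gives (4).

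\emph{The degrees.} Let $s_1,\ldots,s_{2d}$ be indeterminates, and represent $A_d(\FF)$ on the module $\FF[s][u_1,\ldots,u_d]/(u_1^p,\ldots,u_d^p)$ by
$$x_j\mapsto s_j+u_j,\qquad \partial_j\mapsto s_{d+j}+\partial/\partial u_j.$$
Then $z_j$ acts as $s_j^p$. The elements $\beta$ and $\gamma_\alpha$ of $M_r(A_d(\FF))$ become matrices of size $rp^d$ whose entries have degree at most $\kappa_0$ in $s$. So $(\det\beta)^p$ and $(\det\gamma_\alpha)^p$ are polynomials in $z$ of degree at most $\kappa_0rp^d$. If $y_\alpha$ is a root vector, then $y_\alpha^p=\zeta(y_\alpha)$ is a scalar matrix, and hence
$$\zeta(y_\alpha)^{rp^d}=(\det\gamma_\alpha)^p/(\det\beta)^p.$$
By unique factorization, $\zeta(y_\alpha)$ has degree at most $\kappa_0$. The other basis elements are brackets of root vectors, so (3) follows from (4).
\end{proof}

We can now combine the two halves of the argument.

\begin{proof}[Proof of Theorem \ref{thm:main}]
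We first choose the ideals. For (1), consider $\lambda=(2^2,1^2)$ in $\fso_6$ and $\lambda=(3,2^2,1^2)$ in $\fso_9$. For these, \eqref{eq:ineq} reads $6<10$ and $20<24$. By Theorem \ref{thm:poisson} and Lemma \ref{lem:lift}, none of the following orbits is birationally symplectomorphic to a cotangent bundle:
$$\begin{array}{lll}
\g&\text{Jordan type}&\text{transpose}\\ \hline
\fsp_{2n},\ n\ge6&(3^2,2^2,1^{2n-10})&(2n-6,4,2)\\
\fso_N,\ N\ge24\text{ even}&(4^2,3^2,2^2,1^{N-18})&(N-12,6,4,2)\\
\fso_N,\ N\ge37\text{ odd}&(5,4^2,3^2,2^4,1^{N-27})&(N-18,9,5,3,1).
\end{array}$$
The transposes are symplectic partitions in the first two rows and orthogonal in the third, so these orbits are special \cite[\S6.3]{CM}. Losev \cite[Theorem 1.2]{Lo2} proved that the finite $W$-algebra of a special orbit in a classical Lie algebra has a one-dimensional module that has integral central character and is stable under the component group. The corresponding primitive ideal $I$ has multiplicity one and Goldie rank one, by the results recalled in the introduction.

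For (2), take $\lambda=(2^2,1^{n-4})$. Then $i=2$ and $\ell=n-4\ne2$, and \eqref{eq:ineq} reads $2n-6<4n-14$, which holds for $n\ge5$. Let $I$ be any primitive ideal with associated variety $\overline\cO$. If $n$ is even, the transpose $(n,n-2,2)$ shows that $\cO$ is special. By Barbasch and Vogan \cite{BV}, it then occurs for an ideal with trivial central character.

Suppose, in either case, that the Goldie field of $I$ is a Weyl skew field, and apply Proposition \ref{prop:modp} with $p>\max(\mu,2)$. In case (1) we have $\mu=1$, so $\FF(z)=\FF(\cO)$.

In case (2) we claim that $\FF(z)$ is either $\FF(\cO)$ or $\FF(\widetilde\cO)$. By Lemma \ref{lem:model}, $H$ acts transitively on $\cO^\circ$, and the stabilizer of a point is the centralizer of $T$ in the orthogonal group. The reductive part of this centralizer is ${\rm Sp}_2\times{\rm O}_{n-4}$, so it has two components. The Frobenius twist affects neither statement.

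Let $\mathcal Z$ be the preimage of $\cO^\circ$ in the variety given by Proposition \ref{prop:modp}(2). Every $H$-orbit in $\mathcal Z$ has dimension $2d$, so $\mathcal Z$ is a single orbit, and its fibres over $\cO^\circ$ have at most two points. The extension $\FF(z)/\FF(\cO)$ is separable, since its degree is less than $p$. So its degree is at most two. If the degree is two, then $\mathcal Z\times_{\cO^\circ}\widetilde\cO$ has fibres with four points. It therefore has at least two $H$-orbits, each of dimension $2d$, and so it is reducible. This means that $\det C$ is a square in $\FF(z)$. By Lemma \ref{lem:model} it is not a square in $\FF(\cO)$, and the claim follows.

After passing to an infinite subset of the primes, we thus have birational Poisson maps $\psi_p$ from $\Aff^{2d}_\FF$ to $\cO_\FF$ for all our $p$, or, in case (2) only, to $\widetilde\cO_\FF$ for all our $p$. Their coordinates have bounded degree. For the $y_\alpha$ this is Proposition \ref{prop:modp}(3), and for $w$ it follows from $w^2=\det C$.

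Let $k$ be a nonprincipal ultraproduct of the fields $\overline\FF_p$ over these primes. It is algebraically closed of characteristic zero. By the degree bound, the $\psi_p$ define a rational map $\psi$ on $\Aff^{2d}_k$. The equations of the target and the identities $\{y_\alpha,y_{\alpha'}\}=[y_\alpha,y_{\alpha'}]$ have bounded degree, so they hold for $\psi$. Dimension is definable in families of constructible sets, so being injective on a dense open set is a first-order condition on the coefficients of a rational map of bounded degree. Hence $\psi$ is generically injective, and it is dominant because the target is irreducible of dimension $2d$. In characteristic zero it is therefore birational.

So $\cO_k$, or in case (2) possibly $\widetilde\cO_k$, is birationally symplectomorphic to $T^*\Aff^d_k$. In case (1) this contradicts our choice of $\cO$. In case (2) it contradicts Theorem \ref{thm:poisson}, or the additional statement established in its proof.
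\end{proof}

\section{Additional remarks about Goldie fields}
The condition $\ell\ne2$ in our treatment of the double cover cannot be removed. The orbit $\cO$ of type $(3^2,2^2,1^2)$ in $\fsp_{12}$ is the Richardson orbit of a parabolic subgroup $P$ with Levi factor ${\rm GL}_3\times{\rm Sp}_6$ \cite[\S7.3]{CM}. The moment map $T^*(G/P)\to\overline\cO$ is not birational, by Theorem \ref{thm:poisson}. The argument with $H$-orbits in \S3 then shows that $T^*(G/P)$ is birational to $\widetilde\cO$.

This also explains why $n=6$ is excluded from Theorem \ref{thm:main}(2). The ring of global differential operators on $G/P$ is a primitive quotient of $U(\fsp_{12})$ \cite{BB}, and its quotient division ring is that of the Weyl algebra of the big cell. So $U(\fsp_{12})$ has two completely prime primitive ideals, with integral central characters and the same associated variety, of which exactly one satisfies Joseph's conjecture.

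We have not tried to make the ranks in Theorem \ref{thm:main} as small as possible, and we have proved nothing about the exceptional types. Lemma \ref{lem:lead} is not special to classical groups, so the main task there would be to find a reduction that plays the role of $\cO'_q$.

\begin{quest}
For which simple Lie algebras does Joseph's conjecture hold at every integral central character? In particular, does it fail in type $E_8$?
\end{quest}

Our argument passes from the Goldie field to the orbit. A converse would reduce the remaining cases of multiplicity one to a problem in birational geometry.

\begin{quest}
Let $I$ be a primitive ideal of multiplicity one whose orbit is birationally symplectomorphic to $T^*\Aff^d$. Must the Goldie field of $I$ be a Weyl skew field?
\end{quest}

\end{document}
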